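\documentclass{llncs}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb}

\def\CG{{\cal G}}
\def\CP{{\cal P}}
\def\CSUM{{\mathrm{S}\textsc{um}}}
\def\OPT{{\mathrm{OPT}}}

\begin{document}

\title{A Tight Bound on the Quality of One-Round Walks in Network Design: Greedy Online Steiner Forest Is $\Theta(\log k\log\log k)$-Competitive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In the online Steiner forest problem, $k$ pairs of vertices of an undirected graph arrive one at a time and must be connected. The greedy algorithm joins each pair by a cheapest path, counting the edges already bought as free. In 1996, Awerbuch, Azar and Bartal proved that it is $O(\log^2 k)$-competitive and conjectured that it is $O(\log k)$-competitive. We show that its competitive ratio is $\Theta(\log k\log\log k)$, which disproves the conjecture and improves the upper bound. We view a run of the algorithm as a one-round walk in a network design game. An entropy argument gives the upper bound, and a path with chords at many scales gives a matching instance. Both bounds can be stated in terms of a linear program like Bil\`o's, whose variables are the edge costs. The same proofs determine the price of anarchy of ordered cost sharing protocols, for both exact and approximate equilibria, and show that no weighted Shapley protocol is asymptotically better.
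\end{abstract}

\section{Introduction}
A basic way in which a network emerges without coordination is the following. Users arrive one after the other, and each of them buys the cheapest set of links that, together with the existing ones, connects her two terminals. We ask how much more the resulting network can cost than the cheapest one serving all the users. The same ratio has been studied under three names:
\begin{itemize}
\item[$\bullet$] the competitive ratio of the greedy algorithm for online Steiner forest \cite{AAB04};
\item[$\bullet$] the approximation ratio of a one-round walk from the empty strategy profile \cite{MV04}, when each edge is paid by its first user;
\item[$\bullet$] the price of anarchy of ordered cost sharing protocols \cite{CRV10}.
\end{itemize}
For $k$ users, the ratio is known to lie between $\Omega(\log k)$ \cite{IW91} and $O(\log^2k)$ \cite{AAB04}. Awerbuch, Azar and Bartal \cite{AAB04} conjectured that the lower bound is the truth. To the best of our knowledge, neither bound has been improved for general instances since 1996.

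The question can be restated in a form that Bil\`o \cite{B11} introduced for congestion games. The outcome under analysis and the optimum are regarded as constants, while the parameters defining the costs are regarded as variables. The worst instance for the given pair of solutions is then the optimum of a linear program.

\medskip
\noindent{\bf Our Contribution.} We prove that the ratio is $\Theta(\log k\log\log k)$. The upper bound holds for all graphs, arrival orders and tie-breaking rules. The lower bound holds on graphs of maximum degree three, with no ties, and with all the terminals lying on a cheap path. More generally, if each user may pay up to $\beta=1+\epsilon\leq k$ times the cost of her best choice, the ratio is $\Theta(\beta\log k\log(\beta\log k))$.

The lower bound extends from ordered protocols to a class that we call {\em ranked}, which contains the fair protocol and all its weighted versions. Thus ordered protocols are asymptotically optimal in this class. Finally, we consider the variant of the greedy algorithm that identifies the two terminals of each served pair, but forgets the path bought for them. For it, we show that $\log^2k$ is the right order. The results are collected in Figure~\ref{fig1}.

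\begin{figure}
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
\ Measure & \ Known lower bound\ \ & \ Known upper bound\ \ & This paper\\\hline\hline
\ Greedy algorithm & $\Omega(\log k)$ \cite{IW91} & $O(\log^2k)$ \cite{AAB04} & $\Theta(\log k\log\log k)$\\\hline
\ PoA, best ranked protocol\ \ & $\Omega(\log k)$ \cite{CRV10} & $O(\log^2k)$ \cite{CRV10} & $\Theta(\log k\log\log k)$\\\hline
\ $\epsilon$-PoA, ordered protocol & $-$ & $-$ & \ $\Theta(\beta\log k\log(\beta\log k))$\ \ \\\hline
\ Endpoint contraction & $\Omega(\log k)$ \cite{IW91} & $O(\log^2k)$ \cite{AAB04} & $\Omega(\log^2k)$\\\hline
\end{tabular}
\caption{Bounds for undirected networks with $k$ terminal pairs. Here, $\beta=1+\epsilon\leq k$.}\label{fig1}
\end{center}
\end{figure}

\noindent{\bf Related Works.} When all the pairs share a terminal, Imase and Waxman \cite{IW91} show that the greedy algorithm is $O(\log k)$-competitive and that no deterministic online algorithm does better. For arbitrary pairs, Awerbuch et al. \cite{AAB04} group the pairs by the price they pay and show, through a girth argument, that each of $O(\log k)$ groups costs $O(\log k)$ times the optimum. Berman and Coulston \cite{BC97} obtain the ratio $O(\log k)$ with a different algorithm, which also buys edges that the current pair does not need. Gupta and Kumar \cite{GK15} analyze a related greedy rule for the offline problem.

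The closest work is by Bamas, Drygala and Maggiori \cite{BDM22}. They define the {\em contraction} of a pair as the ratio between its original distance and the price it pays, and prove the bound $O(\log k\log\log k)$ for instances whose contraction is polylogarithmic. They also obtain it, by reducing to that case, for a variant of the algorithm on some further instances. The plan of first making all the pairs short is theirs. Our Lemma~\ref{lem:local} carries it out for every instance, and Lemma~\ref{lem:entropy} gives a new proof for short pairs. Our lower bound has contraction one, so it shows that their bound is tight.

On the game-theoretic side, Anshelevich et al. \cite{ADKTWR08} introduce network design games with fair cost sharing. Chen, Roughgarden and Valiant \cite{CRV10} ask which cost sharing protocol minimizes the price of anarchy. For undirected networks with arbitrary pairs, they derive the upper bound $O(\log^2k)$ from \cite{AAB04}, and prove the lower bound $\Omega(\log k)$ using a matching in a graph of large girth. Our instance superimposes many such matchings, with different costs, on a single path.

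We borrow three further ideas, although our proofs do not depend on any external result. Bounding the size of a graph of large girth by the entropy of a random walk is due to Alon, Hoory and Linial \cite{AHL02}. Summing logarithms of volume ratios over scales is familiar from metric embeddings \cite{FRT04}. Building graphs without short cycles by a maximality argument goes back to Erd\H{o}s and Sachs \cite{ES63}. Linear programs related to the one of \cite{B11} appear in \cite{JMMSV03,NR10}.

\medskip
\noindent{\bf Paper Organization.} Section~\ref{sec:def} fixes the model, and Section~\ref{sec:lp} sets up the linear programs. Section~\ref{sec:main} proves the upper and the lower bound. Section~\ref{sec:variants} derives the consequences for the greedy algorithm and for cost sharing. One counting argument is deferred to the Appendix.

\section{Definitions}\label{sec:def}
All logarithms are in base $2$, and $[k]=\{1,\ldots,k\}$.

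A {\em network design game} $\CG$ consists of an undirected graph $G=(V,E)$, a cost $\alpha_e\geq0$ for each edge, and two terminals $s_i,t_i\in V$ for each player $i\in[k]$. We allow $s_i=t_i$, and write $\alpha(F)=\sum_{e\in F}\alpha_e$. The strategy set of player $i$ is the set $\CP_i$ of simple paths from $s_i$ to $t_i$, which we assume to be non-empty. For a profile $K=(P_1,\ldots,P_k)$, let $F_0=\emptyset$ and $F_i=P_1\cup\cdots\cup P_i$. The social cost is $\CSUM(K)=\alpha(F_k)$. Its minimum $\OPT$ is the cost of a cheapest forest connecting each pair.

A {\em protocol} splits the cost of each edge into non-negative shares among its users, and each player pays the sum of her shares. Given $\epsilon\geq0$, we always write $\beta=1+\epsilon$. A profile is an {\em $\epsilon$-approximate pure Nash equilibrium} ($\epsilon$-PNE) if no player pays more than $\beta$ times what she would pay after a unilateral deviation. The $\epsilon$-approximate price of anarchy ($\epsilon$-PoA) of a protocol is the supremum of $\CSUM(K)/\OPT$ over all the games with $k$ players and $\OPT>0$, and over all their $\epsilon$-PNE $K$. For $\epsilon=0$, we write PNE and PoA.

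The {\em ordered protocol} charges each edge to its user of smallest index, so that player $i$ pays $\alpha(P_i\setminus F_{i-1})$. Let $d_i$ be the shortest path distance in $G$ when the edges of $F_{i-1}$ have cost zero, and let $d=d_1$ be the original distance. Then $K$ is an $\epsilon$-PNE if and only if
\begin{equation}\label{eq:ne}
\alpha(P_i\setminus F_{i-1})\leq\beta\, d_i(s_i,t_i)\qquad\forall i\in[k].
\end{equation}
For $\epsilon=0$, these profiles are exactly the outcomes of the one-round walks from the empty profile in the order $1,\ldots,k$, that is, the outputs of the greedy algorithm under all tie-breaking rules. Hence the competitive ratio of the greedy algorithm equals the PoA of the ordered protocol.

A protocol is {\em ranked} if the players can be numbered, independently of the network, so that whenever an edge has exactly two users $i<j$, player $i$ pays at least half of it. The ordered and the fair protocols are ranked. So is any protocol in which two users split the cost in proportion to fixed weights, possibly within priority classes: number the players by class, and then by decreasing weight. This covers the weighted Shapley protocols and their concatenations considered in \cite{CRV10}.

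\section{The Primal-Dual Formulation}\label{sec:lp}
Fix a graph, the terminals, a profile $K$, and a forest $O$ connecting each pair. Once these are constants, condition (\ref{eq:ne}) is linear in the costs. The primal program $LP(K,O)$ is
\begin{displaymath}
\begin{array}{rlr}
maximize & \displaystyle\sum_{e\in F_k}\alpha_e\\
subject\ to\\
\displaystyle\sum_{e\in P_i\setminus F_{i-1}}\alpha_e-\beta\sum_{e\in Q\setminus F_{i-1}}\alpha_e & \leq0, & \quad\forall i\in[k],\ Q\in\CP_i\\
\displaystyle\sum_{e\in O}\alpha_e & =1,\\
\alpha_e & \geq0, & \forall e\in E
\end{array}
\end{displaymath}
The $\epsilon$-PoA of the ordered protocol is the supremum of the values of these programs. Indeed, every $\epsilon$-PNE gives a feasible solution after scaling, and every feasible solution gives a game with $\OPT\leq1$ in which $K$ is an $\epsilon$-PNE. With $[\cdot]$ denoting the indicator of a condition, the dual program $DLP(K,O)$ is
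\begin{displaymath}
\begin{array}{rlr}
minimize & \gamma\\
subject\ to\\
\displaystyle\sum_{i:e\notin F_{i-1}}\sum_{Q\in\CP_i}y_{i,Q}\bigl([e\in P_i]-\beta[e\in Q]\bigr)+\gamma[e\in O] & \geq[e\in F_k], & \forall e\in E\\
y_{i,Q} & \geq0, & \quad\forall i\in[k],\ Q\in\CP_i
\end{array}
\end{displaymath}

The dual can be read in terms of deviations. Take $\beta=1$, and read $y_{i,\cdot}$ as a flow of value $Y_i$ from $s_i$ to $t_i$. An edge of $O\setminus F_k$ can carry $\gamma$ units. An edge outside $O$ that is first bought by player $j$ is free for the players after $j$, and can carry $Y_j-1$ units of the players up to $j$. So a player can deviate along $O$, along the paths of earlier players, and also along the paths of {\em later} players. The last option expresses a trade-off between scales. Many cheap pairs can be served without using $O$ only if the graph contains many cheap shortcuts, and these shortcuts lower the prices of the expensive pairs, whenever those arrive.

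We measure this trade-off by the volumes of balls in the metric $d$. The deviations we use depend on $\alpha$, so we bound every feasible solution of $LP(K,O)$ instead of writing down a solution of $DLP(K,O)$. By strong duality, the two tasks are equivalent. For the lower bound, we choose $K$ and $O$ and exhibit a feasible primal solution.

\section{Application to Ordered Protocols}\label{sec:main}

\subsection{Bounding the Approximate Price of Anarchy}
Let $k\geq16$, fix a feasible solution $\alpha$ of $LP(K,O)$, and let $A=\alpha(F_k)$ be its value. Set
\[
L=\log k,\qquad\delta=1/k,\qquad q=\lceil\log(1040\beta L^2)\rceil,\qquad D_i=d_i(s_i,t_i).
\]
Since $O$ connects each pair, $D_i\leq1$. Summing (\ref{eq:ne}) gives $A\leq\beta\sum_iD_i$. We subdivide edges whenever convenient. A path between original vertices uses all the pieces of an edge or none, so this changes none of these quantities.

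A {\em scale} is a number $c=2^{-j}$, with $j$ an integer, such that $12\delta\leq c\leq1$. There are at most $L$ scales. Player $i$ {\em has scale} $c$ if $c\leq D_i<2c$. A player with no scale has $D_i<24\delta$, so these players contribute at most $24$ to $\sum_iD_i$. For each scale $c$, let
\[
\Gamma_c=16\beta Lc.
\]

The terminals of a player may be far apart in $d$ even if $D_i$ is small. The first lemma replaces almost every pair by one that is also short in $d$.

\begin{lemma}\label{lem:local}
For each scale $c$, there is a set $I_c$ containing all but at most $4A/\Gamma_c$ of the players of scale $c$, with the following property. For each $i\in I_c$ there are vertices $a_i,b_i$, each a terminal of some player of scale $c$, such that
\begin{itemize}
\item[(i)] $d_i(a_i,b_i)\geq c/3$;
\item[(ii)] $a_i$ and $b_i$ are connected in $F_i$;
\item[(iii)] $d(a_i,b_i)\leq\Gamma_c$.
\end{itemize}
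\end{lemma}
\begin{proof}
Process the players of scale $c$ in increasing order. If $d(s_i,t_i)\leq\Gamma_c$, put $i$ in $I_c$ with $(a_i,b_i)=(s_i,t_i)$.

Otherwise $\alpha(P_i)>\Gamma_c$. Call {\em tails} the two end segments of $P_i$ of cost $\Gamma_c/2$, measured with the original costs. They are vertex-disjoint. We {\em accept} a tail if it is vertex-disjoint from all the tails accepted before, and we then call its terminal a {\em center}. Accepted tails are disjoint subsets of $F_k$, so there are at most $2A/\Gamma_c$ of them. Discard every player who has an accepted tail.

Suppose that neither tail of $i$ is accepted. The tail at $s_i$ meets the tail of an earlier center $z$, and the tail at $t_i$ meets the tail of an earlier center $z'$. Thus $d(s_i,z)\leq\Gamma_c$ and $d(t_i,z')\leq\Gamma_c$, and the four vertices $s_i,z,z',t_i$ are connected in $F_i$. If $d_i(s_i,z)\geq c/3$, put $i$ in $I_c$ with $(a_i,b_i)=(s_i,z)$. Failing that, if $d_i(t_i,z')\geq c/3$, put $i$ in $I_c$ with $(a_i,b_i)=(t_i,z')$.

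In the remaining case, discard $i$. Here $D_i\geq c$ and the triangle inequality give $d_i(z,z')>0$. So $z$ and $z'$ lie in different components of $F_{i-1}$, and in the same component of $F_i$. The number of components containing a center therefore drops at step $i$. Over all the steps, this number grows only through the acceptance of a tail, and by at most one each time. Hence the last case occurs at most $2A/\Gamma_c$ times.\qed
\end{proof}

We now discretize $O$, once for all the scales. Consider the trees of $O$ that have positive cost and contain a terminal pair. There are at most $k$ of them. For each such tree $Z$, take a closed tour traversing each of its edges twice, and place $\lceil2\alpha(Z)/\delta\rceil$ equally spaced {\em stations} along it. Then, for each scale $c$ and each $i\in I_c$, add one new station at a visit of a tour to $a_i$, and one at a visit to $b_i$. These are the two {\em ports} of $i$, and we say that they have scale $c$. Distinct stations may be located at the same vertex, and the distance between two stations is the distance between their locations.

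Let $X$ be the set of stations. Let $\sigma$ be the permutation of $X$ that maps each station to the next one on its tour, with coinciding stations ordered arbitrarily. Then
\begin{equation}\label{eq:stations}
|X|\leq2k+k+2k=5k\leq k^2,\qquad d(x,\sigma(x))\leq\delta\quad\forall x\in X.
\end{equation}
A terminal of a player of scale $c$ lies in a tree of cost at least $c$. Hence the cycle of $\sigma$ through a port of scale $c$ has at least $2c/\delta$ stations. We write
\[
B(x,r)=\{y\in X:d(x,y)\leq r\},\qquad N(x,r)=|B(x,r)|.
\]

In the next three lemmas, the scale $c$ is fixed. A {\em hop} is a move between the two ports of some $i\in I_c$, in either direction, and $i$ is its {\em index}. A {\em stride} is a move between any two stations $x,y$, and its length is $d(x,y)$.

\begin{lemma}\label{lem:parity}
If a closed walk of hops and strides has total stride length less than $c/3$, then it uses each index an even number of times.
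\end{lemma}
\begin{proof}
The moves of the walk form a multigraph on $X$ with even degrees. Delete hops of equal index in pairs, until at most one is left for each index. The degrees stay even. Suppose that some hop is left, and let $i$ be the largest remaining index. In a multigraph with even degrees, every edge lies on a cycle. The rest of a cycle through hop $i$ joins the ports of $i$ by strides and by hops of index $j<i$. By (ii), these hops have $d_i$-length zero. Since $d_i\leq d$, we get $d_i(a_i,b_i)<c/3$, contradicting (i).\qed
\end{proof}

Set
\[
T=\left\lfloor\frac{c}{12\delta}\right\rfloor\geq\frac{c}{24\delta},\qquad r=\frac{c}{16},
\]
and consider the following random walk of $T$ steps on $X$. In each step, if the current station is a port of scale $c$, toss a fair coin and, on heads, hop to the other port of the same index. Then, in all cases, stride from the current station to its image under $\sigma$.

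For a fixed starting station, an {\em outcome} $\omega$ is the full sequence of tosses. If it has $J(\omega)$ tosses, its probability is $2^{-J(\omega)}$. Let $Y(\omega)$ be the final station.

\begin{lemma}\label{lem:separate}
For each starting station, the balls $B(Y(\omega),r)$ of distinct outcomes are disjoint.
\end{lemma}
\begin{proof}
We first show that no outcome has two tosses at ports of the same index. Otherwise, choose two such tosses, at steps $u<u'$ and with index $i$, so that $u'-u$ is minimum. Let $y$ be the port of $i$ from which the stride of step $u$ starts. Follow the walk from $y$ up to the toss of step $u'$. If the port reached is not $y$, return to $y$ by hop $i$. By minimality, this closed walk uses each index at most once. Its stride length is at most $T\delta<c/3$, so by Lemma~\ref{lem:parity} it has no hops. Hence $\sigma^{u'-u}(y)=y$. This is impossible, since $u'-u<T<2c/\delta$.

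Now let $\omega\neq\omega'$, and suppose that their balls meet, so that $d(Y(\omega),Y(\omega'))\leq2r$. The two walks coincide until they toss differently at some port $x$, of index $i$. Follow $\omega$ from this toss to its end, stride to $Y(\omega')$, and follow $\omega'$ backwards to $x$. By the first part, this closed walk uses index $i$ exactly once. Its stride length is at most
\[
2T\delta+2r\leq\frac c6+\frac c8<\frac c3,
\]
contradicting Lemma~\ref{lem:parity}.\qed
\end{proof}

So a scale with many players forces the volume of the balls to grow quickly.

\begin{lemma}\label{lem:entropy}
It holds that
\[
T\,|I_c|\leq|X|+\sum_{x\in X}\log\frac{N(x,2^qr)}{N(x,r)}.
\]
\end{lemma}
\begin{proof}
Fix the starting station $x$. If $J(\omega)\leq4L$, then (iii) shows that each point of $B(Y(\omega),r)$ is within distance
\[
4L\Gamma_c+T\delta+r\leq65\beta L^2c\leq2^qr
\]
of $x$. By Lemma~\ref{lem:separate}, the sum of $N(Y(\omega),r)$ over these outcomes is at most $N(x,2^qr)$. The same sum over the other outcomes is at most $|X|$, and each of them satisfies $2^{-J(\omega)/2}\leq k^{-2}\leq1/|X|$. Therefore
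\[
\mathbb{E}\bigl[2^{J/2}N(Y,r)\bigr]=\sum_\omega2^{-J(\omega)/2}N(Y(\omega),r)\leq N(x,2^qr)+1\leq2N(x,2^qr).
\]
By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\tfrac12\,\mathbb{E}[J]+\mathbb{E}[\log N(Y,r)]\leq1+\log N(x,2^qr).
\end{equation}

Now choose $x$ uniformly in $X$. A step of the walk is the average of two permutations, namely the identity and the exchange of all the pairs of ports of scale $c$, followed by $\sigma$. So the position is uniform after every step. In particular, $Y$ is uniform and $\mathbb{E}[J]=2T|I_c|/|X|$. Averaging (\ref{eq:jensen}) over $x$ and multiplying by $|X|$ gives the claim.\qed
\end{proof}

\begin{theorem}\label{thm:upper}
For any $\epsilon\geq0$ and $k\geq16$, the ordered protocol satisfies
\[
\epsilon\mbox{-PoA}\leq\beta\bigl(48+480L(2q+1)\bigr)=O\bigl(\beta\log k\log(\beta\log k)\bigr).
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:local}, the players of scale $c$ outside $I_c$ contribute at most $2c\cdot4A/\Gamma_c=A/(2\beta L)$ to $\sum_iD_i$. Over all the scales, this is at most $A/(2\beta)$.

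Since $c\leq24\delta T$, Lemma~\ref{lem:entropy} gives
\[
\sum_{i\in I_c}D_i\leq2c\,|I_c|\leq48\delta\left(|X|+\sum_{x\in X}\log\frac{N(x,2^qc/16)}{N(x,c/16)}\right).
\]
For fixed $x$, the function $j\mapsto\log N(x,2^j)$ is non-decreasing and takes values in $[0,2L]$. When we sum over the scales, each of its increments is counted at most $q$ times. Using $\delta|X|\leq5$, we obtain
\begin{equation}\label{eq:telescope}
\sum_c\sum_{i\in I_c}D_i\leq48\delta|X|(L+2qL)\leq240L(2q+1).
\end{equation}
Altogether,
\[
A\leq\beta\sum_iD_i\leq24\beta+\frac A2+240\beta L(2q+1).
\]
Solving for $A$ bounds every feasible solution of $LP(K,O)$ as claimed.\qed
\end{proof}

\subsection{A Matching Lower Bounding Instance}
The factor $q$ enters only in (\ref{eq:telescope}), where the same growth of volume is charged by $q$ consecutive scales. This suggests what a tight instance should look like. Many consecutive scales should share the same optimum, and the pairs of each scale should form a graph of large girth on it. The scales should be close enough that the cheap shortcuts cannot yet help the expensive pairs. We now construct such a pair $(K,O)$.

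Let $n=2^M$, and let $g,H\geq1$ and $b\geq0$ be integers. The {\em line} is the path on the vertices $1,\ldots,n$. For $0\leq h<H$, a vertex has {\em level} $h$ if it is an odd multiple of $2^h$. A {\em chord} of level $h$ is an additional edge between two vertices of level $h$. A simple path or cycle, made of line edges and chords, is {\em $h$-short} if it contains at most $g2^h$ line edges and at most $b$ chords of level less than $h$. The number of chords of level at least $h$ is not restricted. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:matching}
Suppose that
\begin{equation}\label{eq:cond}
H\cdot16^g\cdot2^{(H+2)(2b+2)}\leq\sqrt n.
\end{equation}
Then there is a set of vertex-disjoint chords, with at least $n/2^{h+3}$ chords of each level $h<H$, which together with the line contains no $h$-short cycle for any $h<H$.
\end{lemma}

For all sufficiently large $M$, condition (\ref{eq:cond}) holds with $g=\lfloor M/16\rfloor$ in both of the following settings:
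\begin{itemize}
\item[(A)] $H=\lfloor\frac12\log M\rfloor$ and $b=2^H$;
\item[(B)] $1\leq H\leq M/16$ and $b=0$.
\end{itemize}
Indeed, $16^g\leq2^{M/4}$. The other two factors have product $2^{O(\sqrt M\log M)}$ in (A), and at most $M2^{M/8}$ in (B).

\begin{theorem}\label{thm:lower}
For all sufficiently large $k$ and any $\epsilon\geq0$ with $\beta\leq k$, every ranked protocol, and in particular the ordered one, satisfies
\[
\epsilon\mbox{-PoA}=\Omega\bigl(\beta\log k\log(\beta\log k)\bigr).
\]
\end{theorem}
\begin{proof}
Let $n=2^M$ satisfy $k<n\leq2k$, and let $g=\lfloor M/16\rfloor$. If $\beta\leq M$, use setting (A). Otherwise, use setting (B) with $H=\min\{\lfloor\log\beta\rfloor,\lfloor M/16\rfloor\}$. In both cases,
\begin{equation}\label{eq:params}
(b+1)\beta\geq2^H,\qquad H=\Omega(\log(\beta\log k)).
\end{equation}
In (A), the second relation holds because $\beta\log k\leq M^2$. In (B), it holds because $\beta\log k\leq\beta^2$ and $\log\beta\leq M$.

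Let $G$ consist of the line and the chords given by Lemma~\ref{lem:matching}. Each line edge costs $1$, and each chord of level $h$ costs $\beta g2^h$. There are at most $n/2\leq k$ chords. List them by non-increasing level, and let the terminals of player $i$ be the ends of the $i$-th chord. The players are numbered as in the definition of a ranked protocol, and any remaining player has $s_i=t_i$. Let $K$ be the profile in which each player uses her own chord, and let $O$ be the line.

Consider a player $i$ of level $h$. She pays $\beta g2^h$ in $K$. Any other path $Q\in\CP_i$ forms a cycle with her chord, and this cycle is not $h$-short. So one of the following cases occurs.
\begin{itemize}
\item[$\bullet$] $Q$ has more than $g2^h$ line edges. Nobody else uses them, so she pays more than $g2^h$ on $Q$.
\item[$\bullet$] $Q$ has at least $b+1$ chords of level less than $h$. Each of them costs at least $\beta g$, and its only other user comes after $i$. So, by (\ref{eq:params}), she pays at least $(b+1)\beta g/2\geq g2^{H-1}\geq g2^h$ on $Q$.
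\end{itemize}
Hence $K$ is an $\epsilon$-PNE. Finally, $\OPT\leq\alpha(O)<n$, while
\[
\CSUM(K)\geq\sum_{h=0}^{H-1}\frac{n}{2^{h+3}}\cdot\beta g2^h=\frac{\beta gHn}{8}.
\]
The claim follows from $g=\Omega(\log k)$ and (\ref{eq:params}).\qed
\end{proof}

For $\epsilon=0$, the two cases in the proof are the two kinds of paid edges seen in the dual program. Deviations along $O$, helped by the free chords of earlier players, allow each level to cost $\Theta(\log k)$ times the optimum. Deviations along the chords of later players are harmless in our instance because it has only $\Theta(\log\log k)$ levels, and Theorem~\ref{thm:upper} shows that no instance can do substantially better.

\section{The Greedy Algorithm and Cost Sharing Protocols}\label{sec:variants}

\subsection{Bounding the Competitive Ratio}

\begin{theorem}\label{thm:greedy}
Under any tie-breaking rule, the competitive ratio of the greedy algorithm for online Steiner forest is $\Theta(\log k\log\log k)$. As a function of the number $n$ of vertices, it is $\Theta(\log n\log\log n)$.
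\end{theorem}
\begin{proof}
The upper bound in $k$ is Theorem~\ref{thm:upper} with $\epsilon=0$. For the bound in $n$, drop the pairs that pay zero. They add only edges of cost zero, so no distance $d_i$ changes, and the optimum does not increase. Each remaining pair joins two components of $F_{i-1}$, so fewer than $n$ pairs remain.

For the lower bounds, take the instance of Theorem~\ref{thm:lower} with $\epsilon=0$, which has $n=\Theta(k)$ vertices. If the first $i-1$ pairs have bought their chords, then pair $i$ pays in full for line edges and for chords of lower level. In both cases of that proof, a path other than her chord is then strictly more expensive than the chord. By induction, $K$ is the only possible output.\qed
\end{proof}

In this instance the prices are non-increasing, and each pair pays its original distance for a single edge. So the lower bound does not depend on how much of a bought path is made free.

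The upper bound does depend on this. In the {\em endpoint contraction} variant, which is one of the rules discussed in \cite{BDM22}, pair $i$ is charged its current distance, and then only an edge of cost zero between $s_i$ and $t_i$ is added to the graph.

\begin{theorem}\label{thm:endpoint}
With endpoint contraction, the total charge can be $\Omega(\log^2k)\cdot\OPT$, even when the graph is a path.
\end{theorem}
\begin{proof}
Take $n=2^M$ with $k<n\leq2k$, and apply Lemma~\ref{lem:matching} in setting (B) with $g=H=\lfloor M/16\rfloor$. Let the graph be the line alone, with unit costs, and present the ends of the chords by non-increasing level. When a pair of level $h$ arrives, the edges of cost zero are other chords of level at least $h$. Any simple path joining the pair forms a cycle with its chord, and this cycle has no chord of level less than $h$. It is not $h$-short, so it has more than $g2^h$ line edges. The total charge is thus at least $gHn/8$, while $\OPT<n$.\qed
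\end{proof}

Consequently, an analysis that uses only the fact that earlier pairs are connected cannot improve on the bound of \cite{AAB04}. Ours uses the interior of the bought paths in exactly one place, namely Lemma~\ref{lem:local}.

\subsection{Bounding the Price of Anarchy of the Best Protocol}
Theorems~\ref{thm:upper} and~\ref{thm:lower} immediately give the following.

\begin{theorem}
For any $\epsilon\geq0$ with $\beta\leq k$, the smallest $\epsilon$-PoA of a ranked protocol in undirected network design games with $k$ players is $\Theta(\beta\log k\log(\beta\log k))$. The ordered protocol attains this order.
\end{theorem}

Protocols that are tailored to the network need not be ranked, and our lower bound does not cover them. For those, Theorem~\ref{thm:upper} narrows the gap of \cite{CRV10} to one between $\Omega(\log k)$ and $O(\log k\log\log k)$, which we leave open.

\section{Appendix}

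\subsection{Proof of Lemma~\ref{lem:matching}}
\begin{proof}
Consider any set of vertex-disjoint chords, a vertex $v$, and a level $h<H$. We first bound the number of $h$-short paths starting at $v$.

Call the multiples of $2^h$ {\em anchors}. Call a chord {\em high} if its level is at least $h$, and {\em low} otherwise. Both ends of a high chord are anchors. Removing the low chords from an $h$-short path splits it into at most $b+1$ pieces, some of which may be single vertices. We encode each piece by two integers and a word.

If the piece visits no anchor, it is a segment of the line with fewer than $2^h$ edges. We record its signed length, the integer $0$, and the empty word.

Otherwise, the parts before its first anchor and after its last anchor are segments of the line with fewer than $2^h$ edges, and we record their signed lengths. Since the path is simple, the part in between is a sequence of moves of three kinds: $2^h$ line edges to the left, $2^h$ line edges to the right, or the high chord at the current anchor. We record it as a word over three letters. The chords are disjoint, so no two chord moves are consecutive. Hence the number of chord moves in the piece exceeds the number of its line moves by at most one.

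The whole path has at most $g$ line moves. Joining the words of the pieces with a fourth letter as separator, we obtain a word of length at most $2g+(b+1)+b$. There are fewer than $4^{2g+2b+2}$ such words. After padding with zeros, we also have $2b+2$ integers, each taking fewer than $2^{h+1}\leq2^H$ values. These data determine the path, because the low chord that follows a piece is the only chord at its last vertex. So the number of $h$-short paths from $v$ is at most
\[
4^{2g+2b+2}\cdot2^{H(2b+2)}=16^g\cdot2^{(H+2)(2b+2)}.
\]
By (\ref{eq:cond}), at most $\sqrt n$ vertices, including $v$ itself, can be reached from $v$ by a path that is $h$-short for some $h<H$.

Now take an inclusion-maximal set of vertex-disjoint chords that creates no $h$-short cycle for any $h<H$. It exists because the line is acyclic. Suppose that more than $\sqrt n$ vertices of some level are not covered by these chords, and let $v$ be one of them. Then another one, $v'$, is not reached from $v$ by any $h$-short path, for any $h<H$. Adding the chord $vv'$ creates no $h$-short cycle, since removing $vv'$ from such a cycle would leave an $h$-short path from $v$ to $v'$. This contradicts maximality.

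There are $n/2^{h+1}$ vertices of level $h$, and (\ref{eq:cond}) implies $\sqrt n\geq2^{h+2}$. So the number of chords of level $h$ is at least
\[
\frac12\left(\frac{n}{2^{h+1}}-\sqrt n\right)\geq\frac{n}{2^{h+3}},
\]
as required.\qed
\end{proof}

\end{document}
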